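\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\An}{\mathsf{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\title{Transplantation Theorems for the Dunkl Harmonic Oscillator\\ and the Dunkl Transform for Arbitrary Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

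\begin{document}
\maketitle

\begin{abstract}
We prove that the Dunkl harmonic oscillator of an arbitrary finite reflection group is, up to an additive constant, similar on weighted $L^p$ spaces to the classical harmonic oscillator. The similarity is given by a canonical unitary operator, which for the group $\Z_2^d$ sends Hermite functions to generalized Hermite functions. We admit every multiplicity function whose weight is locally integrable, negative ones included. With Lebesgue measure as the reference measure, the range of $p$ is sharp. We also prove that the Dunkl operators are simultaneously similar to the partial derivatives. These results extend transplantation theorems of Kanjin and Guy type from rank one to all root systems. They imply that, on the spaces in question, the spectral multipliers of the Dunkl harmonic oscillator are exactly the Hermite multipliers, and the Dunkl multipliers are exactly the Fourier multipliers.

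\medskip\noindent
\emph{Key words:} Dunkl harmonic oscillator; Dunkl transform; transplantation; negative multiplicity function; generalized Hermite functions; Calogero model; multiplier; Muckenhoupt weight

\smallskip\noindent
\emph{Mathematics Subject Classification:} 42C10; 42B15; 42B20; 42B25; 33C52
\end{abstract}

\section{Introduction}

The Dunkl harmonic oscillator (DHO) is obtained from $-\Delta+\|x\|^2$ by replacing the partial derivatives with Dunkl operators \cite{D1,R2}. It depends on a finite reflection group $G$ and on a multiplicity function $k$. Its $L^p$ theory has been built one operator at a time. For $G=\Z_2^d$, Nowak, Stempak and Szarek \cite{NSS} treated maximal operators, Riesz transforms, square functions and multipliers of Laplace type. They found that negative multiplicities lead to the same results as non-negative ones, as had been seen for the Dunkl Laplacian in \cite{CaSz}. They presented their work as a first step towards a theory for general $G$ and multiplicities of either sign. For general $G$ and $k\ge0$, Riesz transforms, imaginary powers and square functions were studied in \cite{A,AT,BT,LR}, among other papers.

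In one dimension there is a way to treat all multipliers at once. A transplantation theorem says that the map replacing one orthonormal system by another is an isomorphism of $L^p$. Such theorems were proved by Guy \cite{Guy} for Hankel transforms and by Kanjin \cite{Kan} for Laguerre expansions; see also \cite{GHSTV,NS,St,ST}. Their proofs depend on explicit formulas for special functions of one variable. To our knowledge, no such theorem for the DHO or the Dunkl transform has appeared for groups other than $\Z_2^d$.

We prove both theorems for all finite reflection groups. Theorem~\ref{thm:osc} concerns a canonical unitary operator that maps the $n$th Hermite eigenspace onto the $n$th eigenspace of the DHO. It states that this operator is an isomorphism of weighted $L^p$ spaces. Theorem~\ref{thm:tr} is the corresponding result for the Dunkl transform. The only assumption on $k$ is that the Dunkl weight be locally integrable, which for $\Z_2^d$ is the full range considered in \cite{NSS}. Every multiplier theorem, eigenfunction bound or counterexample for Hermite expansions or Fourier integrals on these spaces therefore has an exact Dunkl counterpart; see Corollary~\ref{cor:mult}.

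The proof has two parts. The Dunkl transform is treated by induction on the rank. Near a nonzero frequency it agrees with the Dunkl transform of the stabilizer of that frequency, up to an operator controlled by maximal functions. We carry out this induction for complex multiplicities, so that the result can be differentiated in $k$. The passage to the oscillator rests on an identity, Proposition~\ref{pro:av}. It expresses the sum of the products of the spectral projections of two oscillators as an average of conjugates of the transplantation operator for the transform. The conjugating operators are multiplications by unimodular functions, so they preserve every weighted $L^p$ norm.

Section~\ref{sec:prel} introduces the two settings and the weights. In Section~\ref{sec:main} we state the main results, compare them with earlier work, and reduce them to Theorem~\ref{thm:hol}. That theorem is proved in Section~\ref{sec:ker}. Appendix~I contains the proofs of two elementary lemmas, and Appendix~II is a table of notation.

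\section{Preliminaries}\label{sec:prel}

\subsection{Notation}

Let $R$ be a reduced root system in $\R^d$ consisting of unit vectors. It may be empty and need not span $\R^d$. We write $R_+$ for a positive subsystem, $\sigma_\alpha$ for the reflection in the wall $\alpha^\perp$, and $G$ for the group generated by these reflections. The complement of the walls is $\R^d_{\rm reg}$, and $d_G(x,z)=\min_{g\in G}\|gx-z\|$. A multiplicity function is a $G$-invariant map $k\colon R\to\C$. We put
\begin{gather*}
w(x)=w_k(x)=\prod_{\alpha\in R_+}|\ip{\alpha}{x}|^{2k_\alpha},\qquad
\gamma=\gamma_k=\sum_{\alpha\in R_+}k_\alpha,\qquad d\mu=|w|\,dx,\\
\rho(x)=\prod_{\alpha\in R_+}\big(1+|\ip{\alpha}{x}|\big)^{\re k_\alpha},\qquad \omega=|w|^{1/2}/\rho,
\end{gather*}
and $w^s=w_{sk}$. Note that $\rho(x)\le(1+d_G(x,z))^C\rho(z)$.

A \emph{parabolic subsystem} $S$ is the intersection of $R$ with a linear subspace, and $V_S$ is its span. The parabolic subsystems are exactly the sets $R_x=R\cap x^\perp$, $x\in\R^d$. An index $S$ on any object means that the object is formed in $\R^d$ from $S$ and $k|_S$.

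The symbol $L^p$ refers to Lebesgue measure, and $L^p(W)=L^p(W\,dx)$, where $0<W<\infty$ a.e. A bounded operator on $L^2$ is called bounded on $L^p(W)$ if it satisfies the norm estimate on $L^2\cap L^p(W)$. The Schwartz space is $\Sch$. The constants implicit in $\lesssim$ and $\simeq$ are locally uniform in $k$.

\subsection{Admissible multiplicities and weights}

A real $k$ is \emph{admissible} if $w_k$ is locally integrable. We denote the set of such $k$ by $\K$. The two lemmas of this subsection are proved in Appendix~I.

\begin{Lemma}\label{lem:vol}
\begin{itemize}
\item[(a)] A real $k$ is admissible if and only if $\dim V_S+2\gamma_S>0$ for every nonempty parabolic $S$. In particular, $\K$ is open and convex, and admissibility passes to parabolic subsystems.
\item[(b)] There is $r_0$ with the following property. For each $x$ there are $x_0\in\R^d$ and $r\in[1,r_0]$ such that $\|x-x_0\|\le r$ and $|\ip{\alpha}{x_0}|\ge5r$ for all $\alpha\notin R_{x_0}$. With $S=R_{x_0}$ we then have $|w|\simeq\rho(x)^2|w_S|$ on $B(x_0,4r)$.
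\item[(c)] If $\re k\in\K$, then
\begin{equation}\label{vol}
\mu(B(x,t))\simeq t^d\prod_{\alpha\in R_+}\big(t+|\ip{\alpha}{x}|\big)^{2\re k_\alpha},\qquad x\in\R^d,\quad t>0.
\end{equation}
\end{itemize}
\end{Lemma}

Thus admissibility means $k_i>-1/2$ for $\Z_2^d$, and $k>-1/d$ for the symmetric group acting on $\R^d$. By \eqref{vol}, the measure $\mu$ is doubling. Applying \eqref{vol} also to a slightly larger multiple of $k$, we see that $|w|$ satisfies a reverse H\"older inequality. So $|w|\in A_\infty$, and for some $\varepsilon>0$
\begin{equation}\label{om}
\int_{B(x,1)}\omega^2\,dz\simeq1,\qquad \int_{B(x,1)}\omega^{2+\varepsilon}\,dz\lesssim1,\qquad x\in\R^d.
\end{equation}

Let $k\in\K$ and $1<p<\infty$. We write $W\in A_p^k$ if $W$ is $G$-invariant and
\begin{equation}\label{Ap}
\Big(\int_BW\,w_S^{p/2}\Big)^{1/p}\Big(\int_BW^{1-p'}w_S^{p'/2}\Big)^{1/p'}\le C\int_Bw_S
\end{equation}
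for all parabolic $S\subset S'$ with $S'\neq\varnothing$, almost all $u\in V_{S'}^\perp$, and all balls $B$ of the affine space $u+V_{S'}$. The integrals are taken with respect to Lebesgue measure on that space. Condition \eqref{Ap} says that $Ww_S^{p/2-1}$ is an $A_p$ weight for the measure $w_S\,dx$ on $u+V_{S'}$. The class $A_p^k$ is contained in the corresponding class of each parabolic subsystem, and $W\in A_p^k$ if and only if $W^{1-p'}\in A_{p'}^k$.

\begin{Lemma}\label{lem:wt}
Let $k\in\K$ and $1<p<\infty$.
\begin{itemize}
\item[(a)] If $W\in A_p^k$, then $\{k'\in\K\colon W\in A_p^{k'}\}$ is open and convex and contains $0$. The constant in \eqref{Ap} is locally bounded on this set.
\item[(b)] We have $1\in A_p^k$ if and only if $\frac12\max(p,p')\,k\in\K$.
\item[(c)] If $k\ge0$, then $A_p^k$ consists of the $G$-invariant weights that satisfy the one-dimensional $A_p$ condition uniformly on almost all lines parallel to a root.
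\item[(d)] Let $k\ge0$ and $\gamma_*=\max_{\beta\in R}\sum_{\alpha\in R_+,\,\alpha\not\perp\beta}k_\alpha$. Then $w^{1-p/2}\in A_p^k$ whenever $|1/p-1/2|<1/(4\gamma_*+2)$.
\end{itemize}
\end{Lemma}

\subsection{Dunkl transform setting}

The Dunkl operators
\[
T_\xi f(x)=\partial_\xi f(x)+\sum_{\alpha\in R_+}k_\alpha\ip{\alpha}{\xi}\frac{f(x)-f(\sigma_\alpha x)}{\ip{\alpha}{x}}
\]
commute and satisfy $T_\xi(f\circ g)=(T_{g\xi}f)\circ g$. We write $T^\nu$ for monomials in $T_{e_1},\dots,T_{e_d}$, and we put $\Delta_k=\sum_iT_{e_i}^2$ and $c_k=\int e^{-\|x\|^2/2}w\,dx$.

A multiplicity is called \emph{regular} if no nonconstant polynomial is annihilated by all $T_\xi$. The regular multiplicities form an open set. On this set the Dunkl kernel $E(z,y)=E_k(z,y)$, determined by $T_\xi E(z,\cdot)=\ip{\xi}{z}E(z,\cdot)$ and $E(z,0)=1$, exists and is holomorphic in $k$ and in $z,y\in\C^d$; see \cite{O,DJO} and \cite[Section~2]{R2}. It satisfies
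\[
E(z,y)=E(y,z)=E(gz,gy),\qquad E(\lambda z,y)=E(z,\lambda y),\qquad \overline{E_k(z,y)}=E_{\bar k}(\bar z,\bar y).
\]
The Dunkl transform is $\F_kf(y)=c_k^{-1}\int f(x)E(-ix,y)w(x)\,dx$. For $k\ge0$, polynomials $P,Q$ and $f\in\Sch$, the following identities hold (see \cite{D2,dJ} and \cite[Section~2]{R2}):
\begin{gather}
\int\big(e^{-\Delta_k/2}P\big)\big(e^{-\Delta_k/2}Q\big)e^{-\|x\|^2/2}w\,dx=c_k\,\big(P(T)Q\big)(0),\label{mac}\\
\F_k\big(Pe^{-\|\cdot\|^2/2}\big)(y)=e^{-\|y\|^2/2}\big(e^{\Delta_k/2}P\big)(-iy),\label{gau}\\
\F_k(T_\xi f)(y)=i\ip{\xi}{y}\F_kf(y),\qquad \F_k^2f(x)=f(-x).\label{inv}
\end{gather}

We need them for more general $k$. By analytic continuation, \eqref{mac} holds whenever $\re k\in\K$. It follows that every $k\in\K$ is regular. Otherwise some real homogeneous $P\ne0$ of positive degree would be annihilated by all $T_\xi$, and \eqref{mac} would fail for $Q=P$. Now consider the open set of all $k$ with $\re k\in\K$ such that, for each parabolic $S$, the restriction $k|_S$ is regular and $c_S\ne0$. Let $\Omega$ be its connected component containing $\K$. This set is invariant under complex conjugation, and restriction maps it into $\Omega_S$.

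Let $k\in\Omega$. For $y\in\R^d_{\rm reg}$, the equation defining $E$ reads
\begin{equation}\label{sys}
\partial_\xi E(gz,y)=\ip{gz}{\xi}E(gz,y)+\sum_{\alpha\in R_+}k_\alpha\frac{\ip{\alpha}{\xi}}{\ip{\alpha}{y}}\big(E(\sigma_\alpha gz,y)-E(gz,y)\big),\qquad g\in G.
\end{equation}
As in \cite{dJ}, we apply Gronwall's lemma to $\sum_g|E(gz,ty)|^2$, starting from $t=1/(\|z\|\|y\|)$. This gives $|E(z,y)|\lesssim(1+\|z\|\|y\|)^Ce^{\|\re z\|\|y\|}$ for real $y$. Cauchy's inequalities then yield
\begin{equation}\label{pol}
|\partial_x^\nu E(ix,y)|\lesssim(1+\|y\|)^{|\nu|}(1+\|x\|\|y\|)^C,\qquad x,y\in\R^d,
\end{equation}
with $C$ independent of $\nu$. Hence \eqref{gau} and the first identity in \eqref{inv} continue analytically to $\Omega$. That identity and \eqref{pol} show that $\F_k$ maps $\Sch$ continuously into itself, locally uniformly in $k$. So the second identity in \eqref{inv} also continues to $\Omega$.

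The \emph{modified Dunkl transform} $\U_k=w^{1/2}\F_kw^{-1/2}$ is therefore a bijection of $w^{1/2}\Sch$, with $\U_k^{-1}f(x)=\U_kf(-x)$. Its formal adjoint in $L^2$ is $\U_{\bar k}^{-1}$, and $\U_0$ is the Fourier transform. The transplantation operator of this setting is
\[
\T_k=\U_k^{-1}\U_0 .
\]
It is defined initially on $\mathcal D=\U_0^{-1}C_c^\infty(\R^d_{\rm reg})$, a dense subspace of $L^2$.

\subsection{Dunkl harmonic oscillator setting}

Let $k\in\K$. Conjugating the DHO by $w^{1/2}$ gives the Calogero Hamiltonian with exchange terms,
\[
H_k=w^{1/2}\big({-}\Delta_k+\|x\|^2\big)w^{-1/2}=-\Delta+\|x\|^2+\sum_{\alpha\in R_+}\frac{k_\alpha(k_\alpha-\sigma_\alpha)}{\ip{\alpha}{x}^2}.
\]
It acts as the scalar $2n+d+2\gamma$ on
\[
\E_n^k=\big\{w^{1/2}e^{-\|x\|^2/2}e^{-\Delta_k/4}P\colon\ P\text{ is a homogeneous polynomial of degree }n\big\}.
\]
This is proved in \cite{R1} for $k\ge0$, and it is a polynomial identity in $k$. The spaces $\E_n^k$ are mutually orthogonal by \eqref{mac} and a dilation. They span $L^2$, since polynomials are dense in $L^2(e^{-\|x\|^2}w)$. We write $\Pi_n^k$ for the orthogonal projection onto $\E_n^k$, put $N_k=\sum_nn\Pi_n^k$, and take the self-adjoint realization $H_k=2N_k+d+2\gamma$.

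For general $G$ the eigenspaces have no distinguished bases. We identify them by Kato's parallel transport \cite{Kato}. Since $\K$ is open and convex, $\E_n^{tk}$ has an orthonormal basis depending smoothly on $t\in[0,1]$. For each $f\in\E_n^0$ there is a unique smooth curve $f_t$ in $L^2$ with
\begin{equation}\label{par}
f_0=f,\qquad f_t\in\E_n^{tk},\qquad \partial_tf_t\perp\E_n^{tk}.
\end{equation}
Indeed, in that basis \eqref{par} is a linear differential equation with a skew-Hermitian matrix. We set $\V_kf=f_1$. This defines a unitary operator $\V_k$ on $L^2$. It commutes with $G$ and satisfies
\begin{equation}\label{int}
\V_k\Pi_n^0=\Pi_n^k\V_k,\qquad \V_k(H_0+2\gamma)=H_k\V_k.
\end{equation}

Suppose that $G=\Z_2^d$. Let $h_m^k$, $m\in\N^d$, be the generalized Hermite functions of \cite{NSS} with type parameters $k_i-1/2$, multiplied by $w^{1/2}$. They are tensor products of real orthonormal systems. Hence $\ip{\partial_th_m^{tk}}{h_{m'}^{tk}}$ vanishes unless $m$ and $m'$ differ in exactly one coordinate, and in particular it vanishes when $|m|=|m'|$. So $\V_kh_m^0=h_m^k$, and $\V_k$ is the usual transplantation operator.

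\section{Main results}\label{sec:main}

\subsection{Dunkl harmonic oscillator setting}

\begin{Theorem}\label{thm:osc}
Let $R$ be any root system, $k\in\K$, $1<p<\infty$ and $W\in A_p^k$. Then $\V_k$ and $\V_k^{-1}$ are bounded on $L^p(W)$. They are both bounded on unweighted $L^p$ if and only if $w^{p/2}$ and $w^{p'/2}$ are locally integrable.
\end{Theorem}

For $k\ge0$ the unweighted result covers all $1<p<\infty$. For the symmetric group and $-1/d<k<0$ it holds exactly when $\max(p,p')<2/(d|k|)$.

When $d=1$, the even and odd parts of Theorem~\ref{thm:osc} compare Laguerre functions of Hermite type of orders $\mp1/2$ and $k\mp1/2$. For power weights this is contained in Kanjin's theorem \cite{Kan} and its extensions by Stempak and Trebels \cite{ST} and by Garrig\'os, Harboure, Signes, Torrea and Viviani \cite{GHSTV}. Those papers also compare two arbitrary orders, and they allow more power weights when both orders are large. The case of $\Z_2^d$ with product power weights follows from them by iteration.

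\subsection{Dunkl transform setting}

\begin{Theorem}\label{thm:tr}
Let $R$ be any root system, $k\in\K$, $1<p<\infty$ and $W\in A_p^k$. Then $\T_k$ extends to a unitary operator on $L^2$, and $\T_k$ and $\T_k^{-1}$ are bounded on $L^p(W)$. They are both bounded on unweighted $L^p$ if and only if $w^{p/2}$ and $w^{p'/2}$ are locally integrable.
\end{Theorem}

By \eqref{inv}, the single operator $\T_k$ conjugates every $\partial_\xi$ to $w^{1/2}T_\xi w^{-1/2}$. For $d=1$ the theorem goes back to Guy \cite{Guy}. Stempak \cite{St} extended Guy's result to all orders greater than $-1$, and Nowak and Stempak \cite{NS} studied the rank one Dunkl transplantation operator.

Both theorems will be deduced from the following one, which is proved in Section~\ref{sec:ker}.

\begin{Theorem}\label{thm:hol}
Let $k\in\Omega$. Then $\U_k$ extends to a bounded invertible operator on $L^2$. If $1<p<\infty$ and $W\in A_p^{\re k}$, then $\T_k$ and $\T_k^{-1}$ are bounded on $L^p(W)$. For fixed $p$, the bounds are uniform when $k$ stays in a compact subset of $\Omega$ and the constant in \eqref{Ap} stays bounded.
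\end{Theorem}

For $k\in\K$, formula \eqref{gau} shows that $\U_k=(-i)^n$ on $\E_n^k$. So the extension is the unitary operator $e^{-i\pi N_k/2}$.

In \cite{St}, Hankel transplantation is obtained from Laguerre transplantation by a limiting argument. The next identity lets us go in the opposite direction. For $|\theta|<\pi/2$, let $C_\theta$ be multiplication by $\exp(-\frac i2\|x\|^2\tan\theta)$.

\begin{Proposition}\label{pro:av}
For $k,k'\in\K$ we have, in the strong operator topology of $L^2$,
\begin{equation}\label{av}
\sum_{n\ge0}\Pi_n^{k'}\Pi_n^k=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{i\theta(\gamma_k-\gamma_{k'})}\,C_\theta^{-1}\,\T_{k'}\T_k^{-1}\,C_\theta\,d\theta .
\end{equation}
\end{Proposition}

\begin{proof}
Let $\delta_\theta f(y)=(\cos\theta)^{-d/2}f(y/\cos\theta)$. We first check that
\begin{equation}\label{lens}
e^{-i(\theta+\pi/2)N_k}=e^{i\theta(d/2+\gamma)}\,C_\theta\,\delta_\theta\,\U_k\,C_\theta .
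\end{equation}
For $k\ge0$ this is a form of Mehler's formula, see \cite{R1,BKO}. In general, dilation and analytic continuation in $\lambda$ turn \eqref{gau} into
\[
\F_k\big(Qe^{-\lambda\|\cdot\|^2/2}\big)(y)=\lambda^{-d/2-\gamma}e^{-\|y\|^2/(2\lambda)}\big(e^{\Delta_k/(2\lambda)}Q\big)(-iy/\lambda),\qquad\re\lambda>0.
\]
Take $\lambda=1+i\tan\theta=e^{i\theta}/\cos\theta$ and $Q=e^{-\Delta_k/4}P$, with $P$ homogeneous of degree $n$. Put $r=-ie^{-i\theta}$, so that $\frac1{2\lambda}-\frac14=-\frac{r^2}4$. At the point $y/\cos\theta$ the right-hand side equals
\[
\lambda^{-d/2-\gamma}e^{-\bar\lambda\|y\|^2/2}\big(e^{-r^2\Delta_k/4}P\big)(ry)=\lambda^{-d/2-\gamma}e^{-\bar\lambda\|y\|^2/2}\,r^nQ(y).
\]
Since $w^{1/2}$ is homogeneous of degree $\gamma$, this proves \eqref{lens} on each $\E_n^k$, and hence on $L^2$.

The operators $C_\theta$ and $\delta_\theta$ do not depend on $k$, and $\U_{k'}^{-1}\U_k=\T_{k'}\T_k^{-1}$. With $\phi=\theta+\pi/2$ we therefore get
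\begin{equation}\label{two}
e^{i\phi N_{k'}}e^{-i\phi N_k}=e^{i\theta(\gamma_k-\gamma_{k'})}C_\theta^{-1}\T_{k'}\T_k^{-1}C_\theta .
\end{equation}
Functions in $\E_n^k$ have parity $(-1)^n$, so $\Pi_m^{k'}\Pi_n^k=0$ when $m-n$ is odd. When $m-n$ is even, the mean of $e^{i\phi(m-n)}$ over $(0,\pi)$ is $1$ for $m=n$ and $0$ otherwise. Averaging \eqref{two} over $\phi\in(0,\pi)$ gives \eqref{av}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:osc} and~\ref{thm:tr}]
The boundedness of $\T_k^{\pm1}$ is part of Theorem~\ref{thm:hol}. To treat $\V_k$, let $\mathcal B$ be the Banach algebra of operators bounded on both $L^2$ and $L^p(W)$, normed by the larger of the two operator norms.

By Lemma~\ref{lem:wt}(a) and Theorem~\ref{thm:hol}, the maps $t\mapsto\T_{tk}^{\pm1}$ are bounded in $\mathcal B$ on a complex neighbourhood of $[0,1]$. The function $\ip{\T_{tk}f}{h}$ is holomorphic in $t$ for $f\in\mathcal D$ and $h\in C_c^\infty(\R^d_{\rm reg})$, and by density for all $f,h\in L^2$. By Cauchy's formula, $\T_{tk}$ is holomorphic with values in $\mathcal B$. Hence so is its inverse.

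Each $C_\theta$ is an isometry of $L^2$ and of $L^p(W)$. Thus
\[
Y\mapsto\frac1\pi\int_{-\pi/2}^{\pi/2}e^{i\theta\tau}C_\theta^{-1}YC_\theta\,d\theta
\]
is a bounded linear map on $\mathcal B$, and it is an entire function of $\tau$. By \eqref{av}, the map
\[
\mathcal P(s,t)=\sum_n\Pi_n^{sk}\Pi_n^{tk}
\]
is smooth from $[0,1]^2$ to $\mathcal B$. Put $\mathcal G(t)=\partial_s\mathcal P(s,t)|_{s=t}$. The linear equation $Y'=\mathcal GY$, $Y(0)=I$, has a solution in $\mathcal B$. This solution is invertible in $\mathcal B$, and its inverse solves $Z'=-Z\mathcal G$.

Let $f_t$ satisfy \eqref{par}. Differentiating $f_t=\Pi_n^{tk}f_t$ gives
\[
\partial_tf_t=\big(\partial_t\Pi_n^{tk}\big)f_t=\mathcal G(t)f_t.
\]
By uniqueness of solutions in $L^2$, we have $f_t=Y(t)f_0$. Therefore $\V_k=Y(1)$, and $\V_k^{\pm1}\in\mathcal B$.

For $W=1$, the stated condition is sufficient by Lemma~\ref{lem:wt}(b). Conversely, if a unitary operator and its inverse are bounded on $L^p$, then it is also bounded on $L^{p'}$. The operator $\V_k$ maps the Gaussian to a nonzero multiple of $w^{1/2}e^{-\|x\|^2/2}$. If $0\neq f\in\mathcal D$ and $\U_0f\ge0$, then $\T_kf=w^{1/2}u$ with $u$ continuous and $u(0)>0$. In either case $w^{1/2}$ belongs to $L^p$ and $L^{p'}$ near the origin. By homogeneity it does so near every point.
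\end{proof}

\subsection{Multipliers}

The identity \eqref{int} and the definition of $\T_k$ now give the following.

\begin{Corollary}\label{cor:mult}
Let $k\in\K$, $1<p,q<\infty$, $W\in A_p^k$ and $\widetilde W\in A_q^k$. Let $\|\cdot\|$ denote the operator norm from $L^p(W)$ to $L^q(\widetilde W)$, possibly infinite. For all bounded sequences $(m_n)$ and all $m\in L^\infty(\R^d)$,
\[
\Big\|\sum_nm_n\Pi_n^k\Big\|\simeq\Big\|\sum_nm_n\Pi_n^0\Big\|,\qquad
\big\|\U_k^{-1}m\,\U_k\big\|\simeq\big\|\U_0^{-1}m\,\U_0\big\|.
\]
The constants do not depend on the multiplier.
\end{Corollary}

Here are some examples, with $W=\widetilde W=1$ and exponents allowed by Lemma~\ref{lem:wt}(b).
\begin{itemize}
\item The sharp eigenfunction bounds of Koch and Tataru \cite{KT} hold for $H_k$ and remain sharp. For instance, $\sup_n\|\Pi_n^k\|_{L^2\to L^{2d/(d-2)}}<\infty$ when $d\ge3$ and $k\ge0$.
\item Ces\`aro summability of generalized Hermite expansions has the same critical index as for Hermite expansions, for which see \cite{Th}. In particular, the index does not depend on $G$ or $k$.
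\item The Marcinkiewicz multiplier theorem holds for $\U_k$ in every linear coordinate system, and indicator functions of polyhedra are multipliers.
\item For $d\ge2$ the indicator function of a ball is a multiplier only when $p=2$, by Fefferman's theorem \cite{F}.
\end{itemize}

The multiplier theorems previously known for general $G$ are sufficient conditions of H\"ormander type for $k\ge0$. We refer to Dai and Wang \cite{DW}, Dziuba\'nski and Hejna \cite{DH}, and Chang, Li, Wen and Wu \cite{CLWW}. The last paper reaches smoothness of order greater than $d/2+\gamma$ for arbitrary symbols. These theorems concern $\F_k$ on $L^p(w)$, which corresponds to $W=w^{1-p/2}$ here, and they hold for all $1<p<\infty$. On those spaces Corollary~\ref{cor:mult} gives a necessary and sufficient condition, but only for $p$ in the interval of Lemma~\ref{lem:wt}(d).

\subsection{Further results and comments}

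Corollary~\ref{cor:mult} also holds for multipliers with values in a separable Hilbert space, by the Marcinkiewicz--Zygmund theorem. It therefore applies to square functions built from spectral multipliers. Formula \eqref{two} shows that $e^{itH_k}e^{-itH_0}$ is bounded on $L^p(W)$ uniformly in $t$, for every $W\in A_p^k$. Finally, Theorem~\ref{thm:hol} and Lemmas~\ref{lem:har} and~\ref{lem:sob} below give $|E(ix,y)|\lesssim1/\rho(x)$ for $k\in\Omega$ and $y$ in a compact subset of $\R^d_{\rm reg}$. For $\re k\ge0$ this bound is due to Langen \cite{L}; see also \cite{CLWW}.

We do not claim that the condition $W\in A_p^k$ is necessary for weights other than $W=1$, and we prove no endpoint estimates.

\section{Kernel estimates and the proof of Theorem~\ref{thm:hol}}\label{sec:ker}

In this section $k\in\Omega$. Besides the Cotlar--Stein lemma and the Hausdorff--Young inequality, we use three standard facts, valid for $1<p<\infty$.
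\begin{itemize}
\item[(F1)] Let $\lambda$ be a doubling measure on $\R^d$ and let $v\in A_p(\lambda)$. Then the Hardy--Littlewood maximal operator of $\lambda$ is bounded on $L^p(v\,d\lambda;\ell^2)$. This follows from \cite{Cal} by extrapolation \cite{RdF}.
\item[(F2)] A Calder\'on--Zygmund operator on a space of homogeneous type is bounded on $L^p(v)$ for every $A_p$ weight $v$. The bound depends only on $p$, the doubling and $A_p$ constants, the $L^2$ norm and the constants in the standard estimates; see \cite{AV}.
\item[(F3)] A bounded linear operator on an $L^p$ space is bounded on $L^p(\ell^2)$ with the same norm; see \cite[Chapter~5]{Gr}.
\end{itemize}

\subsection{Preparatory results}

Let $\An=\{1/4<\|y\|<4\}$, fix a unit vector $y_*\in\R^d_{\rm reg}$, and put
\[
e(x,y)=\Big(\sum_{g\in G}|E(igx,y)|^2\Big)^{1/2},\qquad \beta(x)=\Big(\int_\An e(x,y)^2\,d\mu(y)\Big)^{1/2}.
\]
The function $e$ is symmetric and $G$-invariant in each variable, and $e(tx,y)=e(x,ty)$. Part (c) of the next lemma follows R\"osler and de Jeu \cite{RdJ}.

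\begin{Lemma}\label{lem:har}
\begin{itemize}
\item[(a)] We have $e(x,ty)\simeq e(x,y)$ for $x,y\in\R^d$ and $1/4\le t\le4$.
\item[(b)] We have $e(x,y)\simeq e(x,y_*)\lesssim\beta(x)$ for $x\in\R^d$ and $y$ in a fixed compact subset of $\R^d_{\rm reg}$.
\item[(c)] We have $e(ty_*,y_*)\lesssim t^{-\re\gamma}$ for $t\ge1$.
\end{itemize}
\end{Lemma}

\begin{proof}
For $z=ix$ the coefficient $\ip{gz}{\xi}$ in \eqref{sys} is purely imaginary. Therefore, differentiating in $y$,
\[
\big|\partial_\xi\,e(x,y)^2\big|\lesssim e(x,y)^2\sum_{\alpha\in R_+}\Big|\frac{\ip{\alpha}{\xi}}{\ip{\alpha}{y}}\Big|.
\]
Integrating along rays gives (a) for regular $y$, and by continuity for all $y$. For (b) we may assume that $y$ and $y_*$ lie in the same chamber, and we integrate along the segment between them. The bound by $\beta(x)$ follows by integrating over a small ball around $y_*$.

For (c), let $F_g(t)=t^\gamma e^{-it\ip{gy_*}{y_*}}E(igy_*,ty_*)$. By \eqref{sys},
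\[
F_g'(t)=\frac1t\sum_{\alpha\in R_+}k_\alpha e^{-2it\ip{\alpha}{gy_*}\ip{\alpha}{y_*}}F_{\sigma_\alpha g}(t).
\]
None of the frequencies vanishes. So $F'=t^{-1}A'(t)F$ for a matrix $A(t)$ that is bounded together with its derivative. Then $\big((I-A/t)F\big)'=t^{-2}(A-AA')F$, and Gronwall's lemma shows that $F$ is bounded.
\end{proof}

Near any point, the Dunkl operators differ from those of the stabilizer of that point by terms of order zero. In algebraic form this observation is used in \cite{BE}. Call a pair $(O,S)$ a \emph{chart} if $S$ is parabolic and $O$ is a bounded open $G_S$-invariant set whose closure meets no wall $\alpha^\perp$ with $\alpha\notin S$. For $a\in C_c^\infty(O)$ and smooth $u$, direct computation gives
\begin{align*}
T_{S,\xi}(au)=a\,T_\xi u+(\partial_\xi a)u&+\sum_{\alpha\in R_+\cap S}k_\alpha\ip{\alpha}{\xi}\frac{a-a\circ\sigma_\alpha}{\ip{\alpha}{\cdot}}\,u\circ\sigma_\alpha\\
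&-\sum_{\alpha\in R_+\setminus S}k_\alpha\ip{\alpha}{\xi}\frac{a}{\ip{\alpha}{\cdot}}\,(u-u\circ\sigma_\alpha).
\end{align*}
We abbreviate this as
\begin{equation}\label{leib}
T_{S,\xi}(au)=a\,T_\xi u+\sum_{g\in G}a_{\xi,g}\,(u\circ g),\qquad a_{\xi,g}\in C_c^\infty(O).
\end{equation}
The $C^n$ norm of $a_{\xi,g}$ is controlled by the $C^{n+1}$ norm of $a$ and a lower bound for the distance from $O$ to the walls not belonging to $S$.

\begin{Lemma}\label{lem:sob}
There is $n_0$ such that, for all smooth $u$ and all $x\in\R^d$,
\begin{equation}\label{sob}
|u(x)|+\|\nabla u(x)\|\lesssim\rho(x)^{-2}\sum_{|\nu|\le n_0}\int_{d_G(x,z)\le5r_0}|T^\nu u(z)|\,d\mu(z).
\end{equation}
If $\U_k$ is bounded on $L^2$, then $\beta\lesssim1/\rho$.
\end{Lemma}

\begin{proof}
Take $x_0$, $r$ and $S$ from Lemma~\ref{lem:vol}(b). If $v\in C_c^\infty(B(0,4r_0))$, then \eqref{inv} and \eqref{pol} give
\[
|y^\nu\F_Sv(y)|\lesssim(1+\|y\|)^C\int|T_S^\nu v|\,d\mu_S,
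\]
with $C$ independent of $\nu$. The inversion formula and \eqref{pol} now yield, for $n_0$ large,
\[
\sup\big(|v|+\|\nabla v\|\big)\lesssim\sum_{|\nu|\le n_0}\int|T_S^\nu v|\,d\mu_S.
\]
Translation by $x_0$ commutes with $T_{S,\xi}$ and preserves $\mu_S$. So this estimate applies to $v=au$, where $a$ is a standard cutoff supported in $O=B(x_0,4r)$ and equal to $1$ on $B(x_0,2r)$.

The pair $(O,S)$ is a chart, and $O$ is at distance at least $1$ from the other walls. Iterating \eqref{leib}, we write $T_S^\nu(au)$ as a combination of the functions $(T^{\nu'}u)\circ g$ with $|\nu'|\le|\nu|$. The coefficients are supported in $O$ and bounded independently of $x$. Since $|w_S|\simeq\rho(x)^{-2}|w|$ on $O$, we obtain \eqref{sob}.

For the last claim, take $u=\F_k^{-1}h$ with $h\in C_c^\infty(\An)$. Then $\|T^\nu u\|_{L^2(\mu)}\lesssim\|h\|_{L^2(\mu)}$. By \eqref{sob}, \eqref{vol} and the Cauchy--Schwarz inequality,
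\[
\Big|\int h(y)E(ix,y)w(y)\,dy\Big|\lesssim\rho(x)^{-1}\|h\|_{L^2(\mu)}.
\]
It remains to take the supremum over $h$ and to sum over the orbit of $x$.
\end{proof}

For a chart $(O,S)$ with $O\subset\An$ and for $a\in C_c^\infty(O)$, define
\[
\kappa_a(x,z)=\F_S\big[a\,E(ix,\cdot)\big](z).
\]
This kernel compares the transforms of $R$ and $S$. For $S=R$, the recursion in the next proof appears in \cite{CLWW}.

\begin{Lemma}\label{lem:ker}
For every $M\in\N$,
\[
|\kappa_a(x,z)|\lesssim\beta(x)\beta_S(z)\big(1+d_G(x,z)\big)^{-M},\qquad x,z\in\R^d.
\]
The constant depends on $a$ only through bounds for finitely many of its derivatives.
\end{Lemma}

\begin{proof}
For $M=0$ use the Cauchy--Schwarz inequality and the relation $|w_S|\simeq|w|$ on $O$. Next apply $\F_S$ to \eqref{leib} with $u=E(ix,\cdot)$. The result is
\[
i\ip{\xi}{z-x}\,\kappa_a(x,z)=\sum_{g\in G}\kappa_{a_{\xi,g}}(g^{-1}x,z).
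\]
We have $d_G(x,z)\le\|x-z\|$, and both $\beta$ and $d_G(\cdot,z)$ are $G$-invariant. The lemma follows by induction on $M$.
\end{proof}

\subsection{The induction}

We prove Theorem~\ref{thm:hol} by induction on the rank $\dim V_R$, in all ambient dimensions at once. If $R=\varnothing$, then $\T_k=I$. If $V_R\ne\R^d$, then $\U_k$ is the tensor product of the modified Dunkl transform on $V_R$ and the Fourier transform on $V_R^\perp$. So $\T_k$ acts only in the $V_R$ variable. For almost every $u\in V_R^\perp$, the weight $W(u+\cdot)$ satisfies \eqref{Ap} on $V_R$ with the same constant. Fubini's theorem reduces the problem to $V_R$.

From now on we assume that \emph{$R$ spans $\R^d$ and that Theorem~\ref{thm:hol} holds for all proper parabolic subsystems $S$}. By Lemma~\ref{lem:sob}, $\beta_S\lesssim1/\rho_S$ for these $S$.

Fix a radial function $0\le\psi\in C_c^\infty(\An)$ that equals $1$ near the unit sphere and satisfies $\sum_{j\in\Z}\psi(2^{-j}y)^3=1$ for $y\ne0$. A small ball centred at $y\ne0$, paired with $R_y$, is a chart, and $R_y\ne R$ because $R$ spans. A partition of unity therefore gives a finite decomposition
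\begin{equation}\label{dec}
\psi=\sum_la_l,\qquad a_l\in C_c^\infty(O_l),
\end{equation}
where the $(O_l,S_l)$ are charts with $O_l\subset\An$ and $S_l\neq R$.

We do not yet know that $\U_k$ is bounded on $L^2$, so the bound for $\beta$ needs a separate proof.

\begin{Lemma}\label{lem:beta}
We have $\beta\lesssim1/\rho$.
\end{Lemma}

\begin{proof}
\textbf{Step 1: $\beta(x)\lesssim e(x,y_*)$.} Choose $s>2$ with $\frac s2\re k\in\K$. Let $a=a_l$ and $S=S_l$. By Lemma~\ref{lem:ker},
\[
\big|w_S^{1/2}(z)\kappa_a(x,z)\big|\lesssim\beta(x)\,\omega_S(z)\big(1+d_G(x,z)\big)^{-M}.
\]
By \eqref{om}, the norm of this function in $L^{s'}(dz)$ is $\lesssim\beta(x)$. By Lemma~\ref{lem:wt}(b), the induction hypothesis and the Hausdorff--Young inequality, $\U_S=\U_0\T_S^{-1}$ maps $L^{s'}$ to $L^s$. The same is then true of $\U_S^{-1}$. Hence
\[
\big\|w_S^{1/2}a\,E(ix,\cdot)\big\|_{L^s}\lesssim\beta(x).
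\]
Summing over $l$ and over the orbit of $x$, and using Lemma~\ref{lem:har}(a), we get
\[
\big\|e(x,\cdot)|w|^{1/2}\big\|_{L^s(\An)}\lesssim\beta(x).
\]
By H\"older's inequality, the points of $\An$ within distance $\eta$ of the walls contribute at most $C\eta^{1-2/s}\beta(x)^2$ to $\beta(x)^2$. Fix $\eta$ so that this is at most $\beta(x)^2/2$. On the rest of $\An$ we have $e(x,y)\simeq e(x,y_*)$ by Lemma~\ref{lem:har}(b). This proves the claim.

\textbf{Step 2: $e(x,y_*)\lesssim1/\rho(x)$.} This is clear for $\|x\|\le1$. Let $x=ty$ with $t\ge1$ and $\|y\|=1$. We have $e(x,y_*)=e(ty_*,y)$ and $\sum_la_l(y)=1$. So it suffices to estimate $a(y)E(ix',y)$, where $x'=tgy_*$ for some $g\in G$, $a=a_l$ and $y\in O_l$. With $S=S_l$, inversion gives
\begin{equation}\label{rep}
a(y)E(ix',y)=c_S^{-1}\int\kappa_a(x',z)E_S(iz,y)w_S(z)\,dz.
\end{equation}
By Step 1 and Lemma~\ref{lem:har}(c), $\beta(x')\lesssim t^{-\re\gamma}$. Thus Lemma~\ref{lem:ker} gives
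\[
|\kappa_a(x',z)|\lesssim t^{-\re\gamma}\rho_S(z)^{-1}\big(1+d_G(x',z)\big)^{-M}.
\]

Let $2c$ be the distance from $y_*$ to the walls. Where $d_G(x',z)\le ct$, the point $z/t$ stays in a fixed compact subset of $\R^d_{\rm reg}$. There $|w_S(z)|/\rho_S(z)\simeq t^{\re\gamma_S}$, and Lemma~\ref{lem:har}(b) for $S$ gives
\[
|E_S(iz,y)|=|E_S(ix,z/t)|\lesssim\beta_S(x)\lesssim1/\rho_S(x).
\]
This region contributes $\lesssim t^{\re(\gamma_S-\gamma)}/\rho_S(x)$ to \eqref{rep}. That quantity is comparable to $1/\rho(x)$, because $|\ip{\alpha}{x}|\simeq t$ for $\alpha\notin S$.

In the remaining region we have $t+\|z\|\lesssim d_G(x',z)$. By \eqref{pol}, its contribution is $O(t^{-M'})$, where $M'$ is as large as we please. This suffices, since $\rho(x)\lesssim t^C$.
\end{proof}

For a chart $(O,S)$ with $O\subset\An$, a function $b\in C_c^\infty(O)$ and $j\in\Z$, define on $w_S^{1/2}\Sch$
\[
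P_j^b=\U_k^{-1}\,b(2^{-j}\cdot)\,\U_S .
\]
The chart $(\An,R)$ is allowed here. By Fubini's theorem, $P_0^b$ has the kernel
\begin{equation}\label{Pker}
c_k^{-1}\,w^{1/2}(x)\,\kappa_a(x,z)\,w_S^{1/2}(z),\qquad a=b\,w^{1/2}w_S^{-1/2}\in C_c^\infty(O),
\end{equation}
and $P_j^b$ is its conjugate by a dilation. Lemmas~\ref{lem:ker} and~\ref{lem:beta} give, for every $M$,
\begin{equation}\label{dom}
|P_j^bf(x)|\lesssim K_jf(x):=2^{jd}\int\frac{\omega(2^jx)\,\omega_S(2^jz)}{(1+2^jd_G(x,z))^M}\,|f(z)|\,dz .
\end{equation}

\begin{Lemma}\label{lem:FS}
If $M$ is large and $W\in A_p^{\re k}$, then
\[
\Big\|\Big(\sum_j|K_jf_j|^2\Big)^{1/2}\Big\|_{L^p(W)}\lesssim\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{L^p(W)} .
\]
In particular, the $P_j^b$ extend to uniformly bounded operators on $L^2$ that satisfy \eqref{dom}.
\end{Lemma}

\begin{proof}
Put
\[
L_j^Sf(x)=2^{jd}\int\frac{\omega_S(2^jx)\,\omega_S(2^jz)}{(1+2^j\|x-z\|)^M}\,|f(z)|\,dz.
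\]
A fixed proportion of every unit ball lies at a fixed positive distance from the walls. Hence $\int_{B(x,1)}\omega\,\omega_S\gtrsim1$. Composing the kernels, we find that
\[
K_jf(x)\lesssim\sum_{g\in G}\big(L_j^RL_j^Sf\big)(gx).
\]
By \eqref{vol}, $\rho_S(x)\rho_S(z)\gtrsim(1+\|x-z\|)^{-C}\mu_S(B(x,1))$. Splitting the integral into dyadic annuli and using the doubling property, we get
\[
L_j^Sf\lesssim|w_S|^{1/2}\,\mathcal M_S\big(f|w_S|^{-1/2}\big),
\]
where $\mathcal M_S$ is the maximal operator of $\mu_S$. This holds first for $j=0$, and then for all $j$ by dilation. Since $R$ spans, \eqref{Ap} with $S'=R$ says that $W|w_S|^{p/2-1}\in A_p(\mu_S)$. Now apply (F1) for $S$ and for $R$, and use the $G$-invariance of $W$. The last claim is the case $p=2$, $W=1$.
\end{proof}

Let $Q_j^k=\U_k^{-1}\psi(2^{-j}\cdot)\U_k$, which is $P_j^\psi$ for the chart $(\An,R)$. Its adjoint is $Q_j^{\bar k}$. In the next proof we pass to a chamber. This is done in \cite{NSS} for $\Z_2^d$ and in \cite{CLWW0} for general groups.

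\begin{Lemma}\label{lem:LP}
If $W\in A_p^{\re k}$, then $\big\|(\sum_j|Q_j^kf|^2)^{1/2}\big\|_{L^p(W)}\lesssim\|f\|_{L^p(W)}$.
\end{Lemma}

\begin{proof}
By Khintchine's inequality it is enough to bound the finite sums $Q=\sum_j\epsilon_jQ_j^k$, $\epsilon_j=\pm1$, uniformly on $L^p(W)$.

\textbf{The $L^2$ bound.} We claim that for some $\delta>0$
\begin{equation}\label{ao}
\big\|Q_j^{\bar k}Q_0^k\big\|_{L^2\to L^2}\lesssim2^{-\delta j},\qquad j\ge0.
\end{equation}
Taking adjoints, dilating and exchanging $k$ with $\bar k$, we then obtain all the hypotheses of the Cotlar--Stein lemma. So \eqref{ao} implies that $Q$ is uniformly bounded on $L^2$.

Let $\eta=2^{-j/2}$ and $\zeta(x)=\prod_{\alpha\in R_+}\chi(\ip{\alpha}{x}/\eta)$. Here $0\le\chi\le1$ is smooth and even, vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Take $f\in w^{1/2}\Sch$ and put $h=Q_0^kf$. We have $|h|\lesssim K_0f$, and $K_0f/\omega$ has comparable values on each unit ball. By \eqref{om} and H\"older's inequality, $\int_{B(x,1)}(1-\zeta)^2\omega^2\lesssim\eta^{2\delta'}$ for some $\delta'>0$. Thus
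\[
\|(1-\zeta)h\|_2\lesssim\eta^{\delta'}\|K_0f\|_2\lesssim\eta^{\delta'}\|f\|_2 .
\]

To treat $\zeta h$, consider the operators
\[
D_\xi^k=w^{1/2}T_\xi w^{-1/2}=\partial_\xi-\sum_{\alpha\in R_+}k_\alpha\frac{\ip{\alpha}{\xi}}{\ip{\alpha}{x}}\sigma_\alpha,\qquad\|\xi\|=1.
\]
We have $D_\xi^kh=P_0^bf$ with $b=i\ip{\xi}{\cdot}\psi$, so $\|D_\xi^kh\|_2\lesssim\|f\|_2$. The function $\zeta$ is $G$-invariant, vanishes within distance $\eta$ of the walls, and has gradient $O(1/\eta)$. Consequently $\zeta h\in w_{\bar k}^{1/2}\Sch$ and $\|D_\xi^{\bar k}(\zeta h)\|_2\lesssim\eta^{-1}\|f\|_2$. Write $\psi(y)=\sum_niy_nb_n(y)$ with $b_n\in C_c^\infty(\An)$. By \eqref{inv},
\[
Q_j^{\bar k}=2^{-j}\sum_{n=1}^dP_j^{b_n}D_{e_n}^{\bar k},
\]
where the $P_j^{b_n}$ are formed with $\bar k$. Therefore $\|Q_j^{\bar k}(\zeta h)\|_2\lesssim2^{-j/2}\|f\|_2$, and \eqref{ao} follows.

\textbf{The standard estimates.} By \eqref{Pker}, the kernel of $Q$ is $w^{1/2}(x)K(x,z)w^{1/2}(z)$, where
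\[
K(x,z)=c_k^{-1}\sum_j\epsilon_j2^{j(d+2\gamma)}\kappa_\psi(2^jx,2^jz).
\]
Let $\widetilde Qf(x)=\int K(x,z)f(z)\,d\mu(z)$. Since $w/|w|$ is unimodular, the norm of $Q$ on $L^p(W)$ equals the norm of $\widetilde Q$ on $L^p(v\,d\mu)$, where $v=W|w|^{p/2-1}$. In particular, $\widetilde Q$ is uniformly bounded on $L^2(\mu)$.

Applying $T^\nu$ to $\kappa_\psi$ in either variable produces $\kappa_a$ with $a=(\pm iy)^\nu\psi$. So Lemmas~\ref{lem:ker} and~\ref{lem:beta}, together with \eqref{sob} and \eqref{vol}, give
\[
|\kappa_\psi(x,z)|+\|\nabla_{x,z}\kappa_\psi(x,z)\|\lesssim\rho(x)^{-2}\big(1+d_G(x,z)\big)^{-M}.
\]
Put $r=d_G(x,z)>0$. For $n=0,1$ we obtain from \eqref{vol}
\[
\|\nabla_{x,z}^nK(x,z)\|\lesssim\sum_j\frac{2^{jn}(1+2^jr)^{-M}}{\mu(B(x,2^{-j}))}\lesssim\frac1{r^n\,\mu(B(x,r))}.
\]
In the last step we used doubling for $2^{-j}<r$. For $2^{-j}\ge r$ we used reverse doubling, which holds for every doubling measure on $\R^d$.

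Let $\Gamma$ be a closed chamber. It is convex, and $d_G(gx,g'z)=\|x-z\|$ for $x,z\in\Gamma$ and $g,g'\in G$. This identity also gives $\mu(B(x,t)\cap\Gamma)\ge\mu(B(x,t))/|G|$ for $x\in\Gamma$. Thus $(\Gamma,\mu,\|\cdot\|)$ is a space of homogeneous type, and by \eqref{Ap} the restriction of $v$ is an $A_p$ weight on it. Identify $f$ with the tuple $(f\circ g|_\Gamma)_{g\in G}$. Then $\widetilde Q$ becomes a finite matrix of $L^2$-bounded operators on $\Gamma$ with the standard kernels $K(gx,g'z)$. Since $v$ is $G$-invariant, (F2) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hol}]
By \eqref{dec} and the choice of $\psi$,
\begin{equation}\label{fac}
\T_kf=\sum_l\sum_{j\in\Z}Q_j^k\,P_j^{a_l}\,\T_{S_l}\,Q_j^0f,\qquad f\in\mathcal D,
\end{equation}
and only finitely many terms are nonzero. Hence
\[
|\ip{\T_kf}{h}|\le\sum_l\Big\|\Big(\sum_j\big|P_j^{a_l}\T_{S_l}Q_j^0f\big|^2\Big)^{1/2}\Big\|_{L^p(W)}\Big\|\Big(\sum_j\big|Q_j^{\bar k}h\big|^2\Big)^{1/2}\Big\|_{L^{p'}(W^{1-p'})}.
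\]
The second factor is estimated by Lemma~\ref{lem:LP}. In the first factor we remove $P_j^{a_l}$ by Lemma~\ref{lem:FS}. We then remove $\T_{S_l}$ by the induction hypothesis and (F3). What remains is estimated by Lemma~\ref{lem:LP} with $k=0$, which applies by Lemma~\ref{lem:wt}(a). Altogether,
\begin{equation}\label{fin}
|\ip{\T_kf}{h}|\lesssim\|f\|_{L^p(W)}\|h\|_{L^{p'}(W^{1-p'})},\qquad h\in L^2\cap L^{p'}\big(W^{1-p'}\big).
\end{equation}

Take first $p=2$ and $W=1$. Then \eqref{fin} shows that $\U_k^{-1}$, and hence $\U_k$, extends from $C_c^\infty(\R^d_{\rm reg})$ to a bounded operator on $L^2$. By truncation and dominated convergence, the extensions agree with the original operators on $w^{1/2}\Sch$. In particular, they are inverse to each other.

It follows that \eqref{fac} holds for all $f\in L^2$, with convergence in $L^2$. So \eqref{fin} holds for all $f\in L^2\cap L^p(W)$, and $\T_k$ is bounded on $L^p(W)$. Finally, $\T_k^{-1}=\T_{\bar k}^*$ and $W^{1-p'}\in A_{p'}^{\re k}$, so $\T_k^{-1}$ is bounded as well. All the constants above are locally uniform in $k$, and they depend on $W$ only through the constant in \eqref{Ap}. This closes the induction.
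\end{proof}

\appendix

\section{Appendix I}

\begin{proof}[Proof of Lemma~\ref{lem:vol}]
(a) We may assume that $R$ spans $\R^d$. Near a point $x$ we have $w\simeq w_{R_x}$. The function $w_{R_x}$ is homogeneous and invariant under translation by $x$. So $w$ is integrable near $x$ if and only if $w_{R_x}$ is locally integrable. In polar coordinates we see that $k$ is admissible if and only if $d+2\gamma>0$ and $k|_S$ is admissible for all proper parabolic $S$. Induction on the rank gives the claim.

(b) Start with $x_0=x$ and $r=1$. Suppose that $0<|\ip{\alpha}{x_0}|<5r$ for some root $\alpha$. Replace $x_0$ by its orthogonal projection onto $(R_{x_0}\cup\{\alpha\})^\perp$. This moves $x_0$ by at most $Cr$, with $C$ depending only on $R$. Replace $r$ by $(C+1)r$. The rank of $R_{x_0}$ has increased, so the procedure stops after at most $d$ steps.

For $z\in B(x_0,4r)$ and $\alpha\notin S$ we then have $|\ip{\alpha}{z}|\simeq1+|\ip{\alpha}{x}|$. For $\alpha\in S$ we have $1+|\ip{\alpha}{x}|\simeq1$. This gives the comparison of the weights.

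(c) By homogeneity we may take $t=1$. By (b), $\mu(B(x,1))\simeq\rho(x)^2\mu_S(B(x-x_0,1))$. The last factor is comparable to $1$, since $\|x-x_0\|\le r_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wt}]
Let $\langle\cdot\rangle_B$ denote the mean over $B$, and put $[v]_B=\langle v\rangle_B\exp\langle-\log v\rangle_B\ge1$. Boundedness of $[v]_B$ over all balls is the $A_\infty$ condition; see \cite[Chapter~7]{Gr}. The left-hand side of \eqref{Ap}, divided by $\int_Bw_S$, equals
\[
\big[Ww_S^{p/2}\big]_B^{1/p}\,\big[W^{1-p'}w_S^{p'/2}\big]_B^{1/p'}\big/\,[w_S]_B .
\]
We have $[w_S]_B\simeq1$ by Lemma~\ref{lem:vol} applied in $V_{S'}$. Hence \eqref{Ap} says that $Ww_S^{p/2}$ and $W^{1-p'}w_S^{p'/2}$ belong to $A_\infty$, uniformly on the affine spaces in question.

(a) By H\"older's inequality, $\log[v]_B$ is a convex function of $\log v$. This gives convexity in $k'$. For $k'=0$ the condition reduces to the case $S=\varnothing$, which holds by assumption. If $v\in A_\infty$, then $v^{1+\varepsilon}\in A_\infty$ by the reverse H\"older inequality, with $\varepsilon$ and the new constant depending only on $d$ and the $A_\infty$ constant of $v$. Also $|\ip{\alpha}{\cdot}|^s\in A_\infty$ uniformly for $|s|\le1/2$. By convexity, $v\prod_{\alpha\in S\cap R_+}|\ip{\alpha}{\cdot}|^{s_\alpha}\in A_\infty$ uniformly for small $s_\alpha$. This proves openness and local uniformity.

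(b) A weight of the form $w_S^s$ is in $A_\infty$ exactly when it is locally integrable. Now use Lemma~\ref{lem:vol}(a).

(c) For $k\ge0$, \eqref{vol} gives $\sup_Bw_S\lesssim\langle w_S\rangle_B$. So \eqref{Ap} follows from its case $S=\varnothing$, which is the ordinary $A_p$ condition on $u+V_{S'}$. For $S'=\{\pm\alpha\}$ this is the condition on lines. Conversely, the Hardy--Littlewood maximal operator on $u+V_{S'}$ is dominated by a composition of one-dimensional maximal operators along a basis of roots. The condition on lines makes this composition bounded on $L^p(W)$, and that implies the $A_p$ condition on $u+V_{S'}$.

(d) Let $\beta\in R$, and let $\Lambda\le\gamma_*$ be the sum of $k_\alpha$ over the $\alpha\in R_+$ not orthogonal to $\beta$. On almost every line parallel to $\beta$, the weight $w^{1-p/2}$ is a constant times a weighted geometric mean of translates of $|t|^{(2-p)\Lambda}$. These translates are $A_p$ weights when $-1<(2-p)\Lambda<p-1$, that is, when $|1/p-1/2|<1/(4\Lambda+2)$. H\"older's inequality and (c) finish the proof.
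\end{proof}

\section{Appendix II}

The table lists the corresponding objects of the two settings.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}\hline
 & Dunkl harmonic oscillator & Dunkl transform\\ \hline
Operators & $H_k=2N_k+d+2\gamma$ & $D_\xi^k=w^{1/2}T_\xi w^{-1/2}$\\ \hline
Spectral resolution & $\Pi_n^k$, $\E_n^k$ & $\U_k=w^{1/2}\F_kw^{-1/2}$\\ \hline
Transplantation operator & $\V_k$ & $\T_k=\U_k^{-1}\U_0$\\ \hline
Multiplicities & $\K$ & $\K$, $\Omega$\\ \hline
Main results & Theorem~\ref{thm:osc} & Theorems~\ref{thm:tr}, \ref{thm:hol}\\ \hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}\small

\bibitem{A} Amri B., Riesz transforms for Dunkl Hermite expansions, \emph{J. Math. Anal. Appl.} \textbf{423} (2015), 646--659.

\bibitem{AT} Amri B., Tayari H., The $L^p$-continuity of imaginary powers of the Dunkl harmonic oscillator, \emph{Indian J. Pure Appl. Math.} \textbf{46} (2015), 239--249.

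\bibitem{AV} Anderson T.C., Vagharshakyan A., A simple proof of the sharp weighted estimate for Calder\'on--Zygmund operators on homogeneous spaces, \emph{J. Geom. Anal.} \textbf{24} (2014), 1276--1297.

\bibitem{BKO} Ben Sa\"{\i}d S., Kobayashi T., {\O}rsted B., Laguerre semigroup and Dunkl operators, \emph{Compos. Math.} \textbf{148} (2012), 1265--1336.

\bibitem{BE} Bezrukavnikov R., Etingof P., Parabolic induction and restriction functors for rational Cherednik algebras, \emph{Selecta Math. (N.S.)} \textbf{14} (2009), 397--425.

\bibitem{BT} Boggarapu P., Thangavelu S., Mixed norm estimates for the Riesz transforms associated to Dunkl harmonic oscillators, arXiv:1407.1644.

\bibitem{Cal} Calder\'on A.P., Inequalities for the maximal function relative to a metric, \emph{Studia Math.} \textbf{57} (1976), 297--306.

\bibitem{CaSz} Castro A.J., Szarek T.Z., On fundamental harmonic analysis operators in certain Dunkl and Bessel settings, arXiv:1304.2904.

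\bibitem{CLWW0} Chang D.-C., Li J., Wen C., Wu L., Chamber lifting and non-radial Dunkl multipliers, arXiv:2606.01130.

\bibitem{CLWW} Chang D.-C., Li J., Wen C., Wu L., Non-radial Dunkl multipliers at the $L^2$-Sobolev threshold, arXiv:2609.14298.

\bibitem{DW} Dai F., Wang H., A transference theorem for the Dunkl transform and its applications, \emph{J. Funct. Anal.} \textbf{258} (2010), 4052--4074.

\bibitem{dJ} de Jeu M.F.E., The Dunkl transform, \emph{Invent. Math.} \textbf{113} (1993), 147--162.

\bibitem{D1} Dunkl C.F., Differential-difference operators associated to reflection groups, \emph{Trans. Amer. Math. Soc.} \textbf{311} (1989), 167--183.

\bibitem{D2} Dunkl C.F., Integral kernels with reflection group invariance, \emph{Canad. J. Math.} \textbf{43} (1991), 1213--1227.

\bibitem{DJO} Dunkl C.F., de Jeu M.F.E., Opdam E.M., Singular polynomials for finite reflection groups, \emph{Trans. Amer. Math. Soc.} \textbf{346} (1994), 237--256.

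\bibitem{DH} Dziuba\'nski J., Hejna A., H\"ormander's multiplier theorem for the Dunkl transform, \emph{J. Funct. Anal.} \textbf{277} (2019), 2133--2159.

\bibitem{F} Fefferman C., The multiplier problem for the ball, \emph{Ann. of Math.} \textbf{94} (1971), 330--336.

\bibitem{GHSTV} Garrig\'os G., Harboure E., Signes T., Torrea J.L., Viviani B., A sharp weighted transplantation theorem for Laguerre function expansions, \emph{J. Funct. Anal.} \textbf{244} (2007), 247--276.

\bibitem{Gr} Grafakos L., \emph{Classical Fourier analysis}, 3rd ed., Springer, New York, 2014.

\bibitem{Guy} Guy D.L., Hankel multiplier transformations and weighted $p$-norms, \emph{Trans. Amer. Math. Soc.} \textbf{95} (1960), 137--189.

\bibitem{Kan} Kanjin Y., A transplantation theorem for Laguerre series, \emph{Tohoku Math. J.} \textbf{43} (1991), 537--555.

\bibitem{Kato} Kato T., On the adiabatic theorem of quantum mechanics, \emph{J. Phys. Soc. Japan} \textbf{5} (1950), 435--439.

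\bibitem{KT} Koch H., Tataru D., $L^p$ eigenfunction bounds for the Hermite operator, \emph{Duke Math. J.} \textbf{128} (2005), 369--392.

\bibitem{L} Langen L., Uniform bounds on the Dunkl kernel, arXiv:2607.02176.

\bibitem{LR} Langen L., R\"osler M., Littlewood--Paley theory for orthogonal expansions associated with root systems, arXiv:2609.12722.

\bibitem{NS} Nowak A., Stempak K., Relating transplantation and multipliers for Dunkl and Hankel transforms, \emph{Math. Nachr.} \textbf{281} (2008), 1604--1611.

\bibitem{NSS} Nowak A., Stempak K., Szarek T.Z., On harmonic analysis operators in Laguerre--Dunkl and Laguerre-symmetrized settings, \emph{SIGMA} \textbf{12} (2016), 096, arXiv:1602.05369.

\bibitem{O} Opdam E.M., Dunkl operators, Bessel functions and the discriminant of a finite Coxeter group, \emph{Compositio Math.} \textbf{85} (1993), 333--373.

\bibitem{R1} R\"osler M., Generalized Hermite polynomials and the heat equation for Dunkl operators, \emph{Comm. Math. Phys.} \textbf{192} (1998), 519--542.

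\bibitem{R2} R\"osler M., Dunkl operators: theory and applications, in \emph{Orthogonal polynomials and special functions}, Lecture Notes in Math., Vol.~1817, Springer, Berlin, 2003, 93--135.

\bibitem{RdJ} R\"osler M., de Jeu M., Asymptotic analysis for the Dunkl kernel, \emph{J. Approx. Theory} \textbf{119} (2002), 110--126.

\bibitem{RdF} Rubio de Francia J.L., Factorization theory and $A_p$ weights, \emph{Amer. J. Math.} \textbf{106} (1984), 533--547.

\bibitem{St} Stempak K., On connections between Hankel, Laguerre and Jacobi transplantations, \emph{Tohoku Math. J.} \textbf{54} (2002), 471--493.

\bibitem{ST} Stempak K., Trebels W., On weighted transplantation and multipliers for Laguerre expansions, \emph{Math. Ann.} \textbf{300} (1994), 203--219.

\bibitem{Th} Thangavelu S., \emph{Lectures on Hermite and Laguerre expansions}, Princeton University Press, Princeton, NJ, 1993.

\end{thebibliography}

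\end{document}
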